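\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\title{The Average Degree of Edge-Chromatic Critical Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}

\newcommand{\qed}{\rule{2mm}{2mm}}
\newenvironment{proof}{\par\noindent{\bf Proof.}\,}{ $\qed$\medskip}
\newcommand{\df}{\mathrm{def}}
\newcommand{\step}[1]{\par\smallskip\noindent{\em #1}}

\begin{document}
\maketitle

\begin{abstract}
A graph with maximum degree $\Delta$ is {\em $\Delta$-critical} if its edges cannot be properly colored with $\Delta$ colors, while the edges of each proper subgraph can. Vizing conjectured in 1968 that such a graph on $n$ vertices has average degree at least $\Delta-1+3/n$. We settle the asymptotic form of this conjecture by proving that the average degree is at least $\Delta-O(\Delta^{2/3})$. The best earlier bound known to us is $3\Delta/4-O(1)$. It follows that the independence number of a $\Delta$-critical graph is at most $(1/2+O(\Delta^{-1/3}))n$, which is the asymptotic form of a second conjecture of Vizing. The proof finds many short paths around an uncolored edge, and uses Kempe changes, partly chosen at random, to give some of them a prescribed color pattern. We end with a few open problems.
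\end{abstract}

\section{Introduction}

Edge coloring is one of the oldest topics in graph theory. By Vizing's theorem \cite{Vi64}, the chromatic index of a simple graph with maximum degree $\Delta$ is either $\Delta$ or $\Delta+1$, and the graph is accordingly said to be of {\em class $1$} or of {\em class $2$}. A basic question is how dense a graph has to be in order to need the extra color.

It is natural to ask this for minimal examples. A graph $G$ with maximum degree $\Delta$ is {\em $\Delta$-critical} if it is of class $2$ and every proper subgraph of $G$ is $\Delta$-edge-colorable. Odd cycles are the simplest examples. Every class $2$ graph with maximum degree $\Delta$ contains a $\Delta$-critical subgraph: take a minimal subgraph that is not $\Delta$-edge-colorable, and note that its maximum degree is $\Delta$ by Vizing's theorem. Let $\overline d(G)$ denote the average degree of $G$. Vizing \cite{Vi68} conjectured that every $\Delta$-critical graph with $n$ vertices satisfies
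$$\overline d(G)\ge \Delta-1+\frac3n .$$

Fiorini \cite{Fi} proved a lower bound of about $\Delta/2$, and Woodall \cite{Wo07} raised it to $2(\Delta+1)/3$. Cao and Chen \cite{CC1,CC2} improved this to $3\Delta/4-O(1)$, which is the best general bound we are aware of. They also proved in \cite{CC2} that $\overline d(G)\ge(1-\epsilon)\Delta$, provided that both $\Delta$ and the {\em minimum} degree of $G$ are large in terms of $\epsilon$. When $\Delta>n/3$, Vizing's conjecture is a consequence of the Overfull Conjecture. There has been much recent progress on the latter (see \cite{CMS,CFS}), but it concerns graphs whose maximum degree is linear in $n$.

In this paper we prove that $\overline d(G)=(1-o(1))\Delta$, with no assumption on the minimum degree or on $n$. All graphs are finite and simple, and all implicit constants are absolute.

\begin{theorem}\label{t-main}
There is a constant $C$ such that every $\Delta$-critical graph $G$ satisfies
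$$\overline d(G)\ge\Delta-C\Delta^{2/3}.$$
Hence a graph with maximum degree $\Delta$ is of class $1$ whenever all of its subgraphs have average degree less than $\Delta-C\Delta^{2/3}$.
\end{theorem}

The exact conjecture remains open. We obtain Theorem \ref{t-main} from the following bound on the degree sequence.

\begin{theorem}\label{t-tail}
Let $G$ be a $\Delta$-critical graph with $n$ vertices, and let $1\le k\le\Delta$. The number of vertices of degree at most $\Delta-k$ is
$$O\Big(\big(\Delta^{1/3}k^{-2/3}+\Delta k^{-3/2}\big)\,n\Big).$$
\end{theorem}

The proof bears some resemblance to the work of Chakraborty, Fischer, Matsliah and Yuster \cite{CFMY} on rainbow connection. They showed that linear minimum degree forces many edge-disjoint paths of length at most four between suitable vertices. A random edge coloring then gives one of these paths the desired colors. In our setting the short paths are supplied by an abundance of vertices of low degree, and the desired colors are those that allow a coloring of $G-e$ to be extended to the edge $e$. Our colorings must stay proper, so edges cannot be colored independently. However, the components formed by two colors {\em can} be switched independently, and only a few of them meet any given small set of vertices. This turns out to be enough, and the Regularity Lemma used in \cite{CFMY} is not needed.

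Two ingredients are borrowed. Recoloring several edges around a common vertex is Vizing's fan argument \cite{Vi64}. The configuration in Lemma \ref{l-fork} is a version of the {\em fork} of Cao and Chen \cite{CC2}. We claim no novelty for that lemma, and include a short proof to keep the paper self-contained.

Vizing \cite{Vi68} also conjectured that an independent set in a $\Delta$-critical graph contains at most half of the vertices. Woodall \cite{Wo11} proved the bound $3n/5$. Cao, Chen, Jing and Shan \cite{CCJS} proved the bound $(1/2+\epsilon)n$, again assuming that the minimum degree is large. Theorem \ref{t-main} removes this assumption.

\begin{corollary}\label{c-ind}
Every independent set in a $\Delta$-critical graph with $n$ vertices has size at most $(1/2+O(\Delta^{-1/3}))n$.
\end{corollary}

Another consequence concerns graphs on surfaces.

\begin{corollary}\label{c-surf}
A class $2$ graph that embeds in a surface of Euler genus $g\ge1$ has maximum degree at most $\sqrt{6g}+O(g^{1/3})$.
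\end{corollary}

The leading term is best possible. Complete graphs of odd order are of class $2$, and by the Map Color Theorem \cite{Ri} such a surface contains one with $\sqrt{6g}-O(1)$ vertices.

In Section \ref{sec:count} we state two lemmas about short paths and deduce all of the above results from them. The lemmas are proved in Section \ref{sec:recolor}. Section \ref{sec:concl} discusses what is left open.

\section{Counting vertices of low degree}\label{sec:count}

We begin with an outline. A critical graph can be colored except for any one edge $vy$ of our choice. Lemma \ref{l-two} restricts the paths of length two from $v$ to vertices of low degree. By itself, it bounds the number of low-degree vertices whose degree is still linear in $\Delta$. It says nothing when every vertex has only a few neighbors of low degree, as happens when the low degrees are bounded. For that case we use Lemma \ref{l-four}, which restricts the paths of length four.

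\subsection{Two lemmas on short paths}

From now on $G$ is a $\Delta$-critical graph with $n$ vertices. We assume that $\Delta\ge10^4$, since for smaller $\Delta$ both theorems hold by the choice of the constants. The {\em deficiency} of a vertex $x$ is $\df(x)=\Delta-d(x)$, where $d(x)$ is its degree in $G$. A vertex is {\em small} if its degree is at most $\Delta/200$.

A {\em coloring} always means a proper edge coloring with colors from $\{1,\ldots,\Delta\}$. A vertex {\em sees} a color if it is incident with an edge of that color, and {\em misses} it otherwise. In any coloring of a subgraph of $G$, the vertex $x$ misses at least $\df(x)$ colors.

\begin{lemma}\label{l-two}
Let $0<k\le\Delta$ and $\rho=k/\Delta$. Let $L$ be a set of vertices of deficiency at least $k$, and let $r(x)$ be the number of neighbors of $x$ in $L$. Suppose that $vy$ is an edge with $r(y)\ge100/\rho^2$, and that $m$ is an integer with $1\le m\le k/10$. Then more than $r(y)/3-m$ of the neighbors $x$ of $v$ satisfy
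$$r(x)<\frac{32\Delta}{\rho^2m}.$$
\end{lemma}

For the second lemma we need some terminology. Let $v$ be a small vertex, let $vy$ be an edge, and let $\varphi$ be a coloring of $G-vy$. Let $w\ne v$ be a neighbor of $y$ such that $v$ misses $\varphi(yw)$. A {\em leg} is a path $wsz$ such that $s,z\notin\{v,y\}$, the vertex $z$ is small, and $v$ misses $\varphi(ws)$. Its {\em tip} is the edge $sz$. Two legs are {\em disjoint} if their only common vertex is $w$.

\begin{lemma}\label{l-four}
In this situation, neither of the following exists:
\begin{enumerate}
\item $100$ pairwise disjoint legs whose tips all have the same color;
\item $100$ pairwise disjoint legs whose tips have distinct colors, all missed by $v$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{t-tail}}

We first put Lemma \ref{l-two} in a counting form.

\begin{lemma}\label{l-count}
Let $k,\rho,L,r$ be as in Lemma \ref{l-two}, and let $R\ge100/\rho^2$. The number of vertices in $L$ that have a neighbor $y$ with $r(y)\ge R$ is at most
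$$\frac{3200\,\Delta n}{\rho^2R\min\{R,k\}}.$$
\end{lemma}
\begin{proof}
We may assume that such a $y$ exists. Then $\Delta\ge100/\rho^2$, so $k\ge100$. Set $m=\lfloor\min\{R,k\}/10\rfloor\ge\min\{R,k\}/20$, and call a vertex $x$ {\em poor} if $r(x)<32\Delta/(\rho^2m)$. By Lemma \ref{l-two}, each of the vertices we are counting has more than $R/3-R/10>R/5$ poor neighbors. On the other hand, there are at most $32\Delta n/(\rho^2m)$ adjacent pairs $(v,x)$ with $v\in L$ and $x$ poor.
\end{proof}

Next we combine the two lemmas to bound the number of small vertices.

\begin{lemma}\label{l-small}
The number of small vertices is $O(\Delta^{-1/3}n)$.
\end{lemma}
\begin{proof}
Let $L$ be the set of small vertices, and let $R=\Delta^{2/3}\ge400$. Let $L^*$ consist of the vertices in $L$ all of whose neighbors have fewer than $R$ neighbors in $L$. Lemma \ref{l-count} with $k=\Delta/2$ gives $|L\setminus L^*|=O(\Delta^{-1/3}n)$, so it remains to bound $|L^*|$.

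For every $v\in L^*$ and every neighbor $y$ of $v$, fix a coloring $\varphi_{vy}$ of $G-vy$. In this coloring $v$ misses more than $\Delta/2$ colors, and $y$ sees all of them, since otherwise $vy$ could be colored. For each edge $yw$ whose color is missed by $v$, we {\em mark} the path $wyv$, give it weight $1/d(v)$, and charge this weight to $w$. The total weight is at least $|L^*|\Delta/2$. It therefore suffices to show that every vertex is charged $O(R)$.

Fix a vertex $w$ with positive charge. Among the marked paths that start at $w$, choose a path $wyv$ for which $d=d(v)$ is smallest, and let $\varphi=\varphi_{vy}$. Every marked path $wsz$ then has weight at most $1/d$.

Consider a vertex $u\ne w$. It is the middle vertex of at most $R$ of these paths, by the definition of $L^*$. It is the last vertex of at most $d(u)$ of them, each of weight $1/d(u)$. So the marked paths from $w$ that contain $u$ have total weight at most $R+1$.

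Discard the paths that contain $v$ or $y$; their weight is at most $2(R+1)$. Then discard the paths $wsz$ for which $v$ sees $\varphi(ws)$. There are at most $d$ choices for $s$, so their weight is at most $d\cdot R/d=R$. All the remaining paths are legs.

Distinct edges of the same color are disjoint, and an edge is the tip of at most two legs. By the first part of Lemma \ref{l-four}, each color therefore occurs on the tips of fewer than $200$ of our legs, and these legs have weight at most $200/d$. Discard the legs whose tip has a color seen by $v$; their weight is at most $200$.

Now repeatedly select a remaining leg, and discard every leg that is not disjoint from it or has the same tip color. Each round removes weight at most $2(R+1)+200$. By the second part of Lemma \ref{l-four}, nothing is left after at most $99$ rounds. Thus $w$ is charged $O(R)$, as required.
\end{proof}

We can now prove Theorem \ref{t-tail}. Since $\Delta^{-1/3}\le\Delta^{1/3}k^{-2/3}$, Lemma \ref{l-small} takes care of the small vertices. Let $L$ be the set of vertices that have deficiency at least $k$ and are not small. Put $\rho=k/\Delta$ and
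$$R=100\big(\Delta^{4/3}k^{-2/3}+\Delta^2k^{-3/2}\big),$$
and note that $R\ge100/\rho^2$. There are at most $Rn$ adjacent pairs $(v,x)$ with $v\in L$ and $r(x)<R$. Hence at most $200Rn/\Delta$ vertices of $L$ have $r(x)<R$ for all of their neighbors $x$. The other vertices of $L$ are counted by Lemma \ref{l-count}. Therefore
$$\frac{|L|}{n}\le\frac{200R}{\Delta}+3200\Big(\frac{\Delta^3}{k^2R^2}+\frac{\Delta^3}{k^3R}\Big)=O\big(\Delta^{1/3}k^{-2/3}+\Delta k^{-3/2}\big).\qquad\qed$$

\subsection{Proof of Theorem \ref{t-main} and the corollaries}

{\bf Proof of Theorem \ref{t-main}.}\,
Let $n_k$ be the number of vertices of deficiency at least $k$. We use $n_k\le n$ for $k\le\Delta^{2/3}$, and Theorem \ref{t-tail} for larger $k$. This gives
$$\sum_x\df(x)=\sum_{k=1}^{\Delta}n_k\le\Delta^{2/3}n+O(n)\sum_{\Delta^{2/3}<k\le\Delta}\big(\Delta^{1/3}k^{-2/3}+\Delta k^{-3/2}\big)=O(\Delta^{2/3}n),$$
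which is the first assertion. The second follows by passing to a $\Delta$-critical subgraph. \qed

\medskip\noindent
{\bf Proof of Corollary \ref{c-ind}.}\,
Let $I$ be an independent set. Counting the edges that leave $I$ gives $\Delta|I|-\sum_{x\in I}\df(x)\le\Delta(n-|I|)$. The sum is $O(\Delta^{2/3}n)$ by Theorem \ref{t-main}. \qed

\medskip\noindent
{\bf Proof of Corollary \ref{c-surf}.}\,
Pass to a $\Delta$-critical subgraph, which has $n>\Delta$ vertices. By Euler's formula its average degree is at most $6+6g/n\le6+6g/\Delta$. Theorem \ref{t-main} gives $\Delta^2\le6g+O(\Delta^{5/3})$. Hence $\Delta=O(\sqrt g)$, and then $\Delta^2\le6g+O(g^{5/6})$. \qed

\section{Recoloring along short paths}\label{sec:recolor}

Both lemmas are proved by contradiction. We start with a coloring of $G-vy$ and modify it, until a few short paths carry a color pattern that lets us color $vy$.

\subsection{Switching chains at random}

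Let $\alpha$ and $\beta$ be distinct colors. An {\em $(\alpha,\beta)$-chain} is a component of the spanning subgraph formed by the edges colored $\alpha$ or $\beta$. It is an even cycle or a path, possibly a single vertex. A vertex that sees exactly one of the two colors is an end of its chain, and a vertex that misses both forms a chain by itself.

To {\em switch} a chain is to interchange $\alpha$ and $\beta$ on it; this is also known as a Kempe change. The result is again a coloring, and the set of missed colors changes only at the two ends of the chain. The following fact is standard.

\begin{obs}\label{o-kempe}
Suppose that in a coloring of $G-vy$ the vertex $y$ misses $\alpha$ and the vertex $v$ misses $\beta$. Then $\alpha\ne\beta$, and some $(\alpha,\beta)$-chain is a path with ends $y$ and $v$.
\end{obs}

Indeed, otherwise $v$ and $y$ would miss a common color, possibly after we switch the chain of $y$, and $G$ would be $\Delta$-edge-colorable.

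The next lemma is loosely analogous to the random coloring in \cite{CFMY}. It forces a prescribed color to be missing at many vertices, while protecting given vertices and colors.

\begin{lemma}\label{l-random}
Let $k,\rho,L$ be as in Lemma \ref{l-two}, and fix a coloring of a subgraph of $G$. Consider a list of $N$ vertices of $L$, in which no vertex appears more than $q$ times. Let $X$ be a set of vertices, let $B$ be a set of at most $k/2$ colors, and let $\tau\in B$. Then for some color $\gamma\notin B$ we can switch a set of $(\tau,\gamma)$-chains, none of which meets $X$, so that afterwards at least $\rho N/4-q|X|$ entries of the list miss $\tau$.
\end{lemma}
\begin{proof}
Every entry misses at least $k/2$ colors outside $B$. So some color $\gamma\notin B$ is missed by at least $\rho N/2$ entries. Switch each $(\tau,\gamma)$-chain that avoids $X$ with probability $1/2$, independently of the others.

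An entry that misses both $\gamma$ and $\tau$ continues to do so. An entry that misses $\gamma$ and sees $\tau$ is an end of its chain, and it will miss $\tau$ exactly when this chain is switched. At most $2q|X|$ entries are ends of chains that meet $X$. Hence the expected number of entries that miss $\tau$ is at least $(\rho N/2-2q|X|)/2$.
\end{proof}

We emphasize that this operation changes no edge at a vertex of $X$, and changes no color class in $B\setminus\{\tau\}$.

\subsection{Proof of Lemma \ref{l-two}}

Let $Z$ be the set of neighbors of $y$ in $L\setminus\{v\}$, so that $|Z|\ge r(y)-1\ge99/\rho^2$. Let $t=\lceil5/\rho\rceil\le6/\rho$. Since $k=\rho\Delta\ge\rho\,r(y)\ge100/\rho$, we have
$$k\ge100,\qquad t\le0.06k,\qquad t\le0.06\,r(y).$$
Take a coloring of $G-vy$, and let $\alpha$ be a color missed by $y$. If $y$ sees a color $c$, we write $y_c$ for the other end of the edge of color $c$ at $y$. We define $v_c$ in the same way.

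\step{Step 1: many colors can be freed at $y$.}
Apply Lemma \ref{l-random} to $Z$, with $X=\{y\}$, $B=\{\alpha\}$ and $\tau=\alpha$. Afterwards at least $\rho|Z|/4-1\ge t$ vertices of $Z$ miss $\alpha$. Choose $t$ of them, and let $F_1=\{c_1,\ldots,c_t\}$ be the colors of the edges that join them to $y$.

Initially no vertex of $Z$ is {\em served}. For $i=1,\ldots,t$ in turn, apply Lemma \ref{l-random} to the vertices of $Z$ that are not yet served, with $X=\{y\}$, $B=F_1\cup\{\alpha\}$ and $\tau=c_i$. Those of them that now miss $c_i$ become served. Later rounds do not involve $c_i$, so they keep missing it. As long as fewer than half of the vertices of $Z$ are served, a round serves at least $\rho|Z|/8-1\ge\rho|Z|/10$ new ones. As $t\ge5/\rho$, at least half of $Z$ is served at the end.

Let $F$ be the set of colors $c\notin F_1$ such that $y_c$ is a served vertex. Then $|F|\ge|Z|/2-t\ge r(y)/3$. For each $c\in F$ there is a color $c^*\in F_1$ such that
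\begin{equation}\label{e-fan}
y_c\ \mbox{misses}\ c^*,\qquad\mbox{and both $y_{c^*}$ and $y$ miss $\alpha$.}
\end{equation}
If we recolor $yy_{c^*}$ with $\alpha$ and then $yy_c$ with $c^*$, we obtain a coloring in which $y$ misses $c$, and no edge at $v$ has changed. So $v$ sees every color in $F$. Using only the first of these two recolorings, we find that $v$ also sees every color in $F_1$.

The vertices $v_c$ with $c\in F$ are distinct neighbors of $v$, different from $y$. It is enough to prove that fewer than $m$ of them satisfy $r(v_c)\ge32\Delta/(\rho^2m)$. Suppose instead that this inequality holds for all $c$ in a set $F_0\subseteq F$ of size $m$.

\step{Step 2: giving many paths the right pattern.}
Let $\beta$ be a color missed by $v$. Then $\beta\notin F_0\cup F_1\cup\{\alpha\}$. Put $B=F_0\cup F_1\cup\{\alpha,\beta\}$, so that $|B|=m+t+2\le k/2$. Consider the pairs $(c,z)$ such that $c\in F_0$ and $z\in L$ is a neighbor of $v_c$. There are at least $32\Delta/\rho^2$ of them, and each $z$ occurs in at most $m$.

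Apply Lemma \ref{l-random} to the list of second coordinates, with this $B$, with $X=\{v\}$ and with $\tau=\beta$. We obtain at least $8\Delta/\rho-m$ pairs in which $z$ misses $\beta$, and we keep only these. Next, for each $c\in F_0$ in turn, apply Lemma \ref{l-random} to the vertices $z$ that are still paired with $c$. Here we use the same $B$, with $X=\{v,y\}$, $q=1$ and $\tau=c$. Call a pair $(c,z)$ {\em good} if $z$ now misses both $\beta$ and $c$. No application disturbs the outcome of an earlier one, so the number of good pairs is at least
$$\frac\rho4\Big(\frac{8\Delta}{\rho}-m\Big)-2m\ge2\Delta-3m.$$

During this step no edge at $v$ has changed. No color class in $F_1\cup\{\alpha\}$ has changed either, and the edges $yy_c$ with $c\in F_0$ have kept their colors. Hence $v$ still misses $\beta$, and (\ref{e-fan}) still holds for all $c\in F_0$.

\step{Step 3: coloring $vy$.}
Discard the good pairs $(c,z)$ for which the edge $v_cz$ has color $\alpha$ or $c^*$. At least $2\Delta-5m>\Delta$ pairs remain. So there are two of them, $(c,z)$ and $(c',z')$, such that $v_cz$ and $v_{c'}z'$ have the same color $\delta$. Since the coloring is proper, $z\ne z'$. Neither of these vertices is $v$ or $y$, because $v$ and $y$ see all the colors in $F_0$.

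Both $z$ and $z'$ miss $\beta$ and see $\delta$, so they are ends of $(\beta,\delta)$-chains. As $v$ also misses $\beta$, its chain contains at most one of them. Assume that it does not contain $z$, and switch the chain of $z$. Now $v_cz$ has color $\beta$, and $v$ still misses $\beta$. Since $\delta\notin\{\alpha,c^*,c\}$, the vertex $z$ still misses $c$, and (\ref{e-fan}) still holds for $c$.

The path $zv_cv$ is now a $(\beta,c)$-chain, and it does not contain $y$. After we switch it, $v$ misses $c$. We can therefore recolor $yy_{c^*}$ with $\alpha$, recolor $yy_c$ with $c^*$, and give $vy$ the color $c$. This is a coloring of $G$, a contradiction. \qed

\subsection{Proof of Lemma \ref{l-four}}

The pattern that we aim for is described in the next lemma, whose proof is postponed to Section \ref{sec:fork}.

\begin{lemma}\label{l-fork}
There is no coloring $\varphi$ of $G-vy$ with the following properties, where the seven vertices $v,y,w,s,t,z,z'$ are distinct:
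\begin{enumerate}
\item $\varphi(yw)=2$, $\varphi(ws)=3$, $\varphi(wt)=4$, $\varphi(sz)=1$ and $\varphi(tz')=2$;
\item $y$ misses $1$, both $v$ and $z$ miss $2,3,4$, and $z'$ misses $1,3,4$.
\end{enumerate}
\end{lemma}

Suppose that there are $100$ legs $ws_iz_i$ as in one of the two parts of Lemma \ref{l-four}. Rename the colors so that $y$ misses $1$ and $\varphi(yw)=2$. Let $a_i$ be the color of $ws_i$, and let $b_i$ be the color of the tip $s_iz_i$. We will switch chains and discard legs. Throughout, $y$ keeps missing $1$, the edge $yw$ keeps the color $2$, and the set of colors missed by $v$ does not change.

A color is {\em fresh} if it is missed by $v$ and by all the current $z_i$, and it does not appear on $yw$ or on any of the current legs. At most $101\Delta/200+101<\Delta$ colors fail to be fresh, so a fresh color is always available. Note that $1$ is not fresh, since $v$ sees it. We will use the following consequence of Observation \ref{o-kempe} repeatedly.

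\begin{quote}
$(*)$ If $v$ misses $\mu$, and a vertex $z\notin\{v,y\}$ misses $1$ or $\mu$, then the $(1,\mu)$-chain of $z$ avoids $v$ and $y$. If $\mu=2$, it also avoids $w$.
\end{quote}

\step{Step 1: making all colors on the legs distinct.}
We claim that we can reach $33$ legs whose $66$ edges have distinct colors, all different from $2$ and all missed by $v$.

In the second case of the lemma, discard the leg with $b_i=2$, if there is one. Join two legs if the tip of one has the same color as the first edge of the other. This graph has maximum degree at most $2$, and so it has an independent set of size $33$.

In the first case, let $c$ be the common color of the tips; it differs from all the $a_i$. Take a fresh color $g$. Each $z_i$ whose tip still has color $c$ is an end of a $(c,g)$-chain, and the chains through $v$ and $y$ have at most four ends altogether. So if at least five such legs remain, we can switch the chain of one of them without touching $v$ or $y$. Its tip gets the color $g$. At most one other leg is affected, and we discard it. Doing this $33$ times, with a new fresh color each time, proves the claim.

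\step{Step 2: separating the legs.}
Treat the colors $1$, $2$ and all the $a_j$ and $b_j$ one at a time, as follows. For such a color $\mu$, take a fresh color $g$. Every $z_i$ that sees $\mu$ is an end of a $(\mu,g)$-chain. Switch all of these chains, except for a chain that contains $yw$ or an edge of a leg. For $\mu=1$ there is no such exceptional chain, by $(*)$. For any other $\mu$ there is at most one, since just one of these edges has color $\mu$ and none has color $g$.

The color class of $\mu$ is not changed again during this step. So at the end no $z_i$ sees $1$, and each of the other treated colors is seen by at most two of the $z_i$.

Discard two legs, including those for which $z_i$ sees $2$. On the remaining $31$ legs, join $i$ and $j\ne i$ if $z_i$ sees $a_j$ or $b_j$. As $z_j$ itself sees $b_j$, this graph has at most $3\cdot31$ edges. By Tur\'an's theorem it has an independent set of size at least $31/7$. We thus obtain four legs, numbered $1,\ldots,4$, such that each $z_i$ misses $1$, $2$, and the colors of the other three legs.

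\step{Step 3: separating a leg from itself.}
It is still possible that $z_i$ sees $a_i$. Call a leg $wsz$ {\em clean} if $z$ misses $1$, $2$ and the color of $ws$. We show how to make one of the first two legs clean, with its first edge colored $a_1$ or $a_2$. Assume that neither of them is clean, so $z_1$ sees $a_1$ and $z_2$ sees $a_2$. Let $g$ be fresh. By $(*)$, all the chains below avoid $v$ and $y$.

Switch the $(1,a_1)$-chain of $z_1$, so that $z_1$ sees $1$ and misses $a_1$. If this chain avoids $w$, switch the $(1,g)$-chain of $z_1$, and the first leg is clean. Otherwise $ws_1$ now has color $1$. In that case switch the $(1,2)$-chain of $z_1$, which avoids $w$. Now $z_1$ sees $2$ and misses $1,a_1,a_2$. The vertex $z_2$ has not been affected so far.

Next switch the $(1,a_2)$-chain of $z_2$, which does not contain $z_1$. If it avoids $w$, switch the $(1,g)$-chain of $z_2$, and the second leg is clean. Otherwise $ws_1$ now has color $a_2$, which is missed by $z_1$. We then switch the $(1,2)$-chain of $z_1$, followed by the $(1,g)$-chain of $z_1$, and the first leg is clean.

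Only the colors $1,2,a_1,a_2,g$ were involved. They do not appear on any tip or on the last two legs, and they are missed by $z_3$ and $z_4$. Keep the clean leg and discard its partner. In the same way we obtain a clean leg from the last two legs, without affecting the one that we kept.

\step{Step 4: producing the fork.}
We now have two clean legs $wsz$ and $wtz'$, and each of $z,z'$ misses the colors of the other leg. Rename the colors so that $ws$, $wt$, $sz$, $tz'$ have colors $3$, $4$, $5$, $6$, respectively. Then $v$ misses $2,\ldots,6$. Among the colors $1,\ldots,6$, the vertex $z$ sees only $5$ and the vertex $z'$ sees only $6$.

Switch the $(1,6)$-chain of $z'$, and then the $(1,2)$-chain of $z'$. This gives $tz'$ the color $2$, and does not affect $z$. Then switch the $(1,5)$-chain of $z$. This gives $sz$ the color $1$, and does not affect $z'$. By $(*)$ all three chains avoid $v$ and $y$, and none of them involves the colors $3$ or $4$. The resulting coloring contradicts Lemma \ref{l-fork}. \qed

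\subsection{Proof of Lemma \ref{l-fork}}\label{sec:fork}

Suppose that such a coloring exists, and uncolor the five edges $yw,ws,wt,sz,tz'$. From now on we use only the colors $1,2,3,4$. The vertices $z$ and $z'$ miss all four of them, and will continue to do so. With each of $v,y,w,s,t$ we associate a {\em list} of colors that it misses. Writing $234$ for $\{2,3,4\}$ and so on, the initial lists are
$$v:234,\qquad y:12,\qquad w:234,\qquad s:13,\qquad t:24 .$$

It is enough to color the edges $vy,yw,ws,wt$ properly, each with a color that belongs to the lists of both of its ends. We call such a quadruple of colors a {\em completion}. Given a completion, we give $sz$ the other color in the list of $s$, and $tz'$ the other color in the list of $t$. This yields a coloring of $G$, a contradiction.

Given two colors $i$ and $j$, call one of the five vertices {\em active} if its list contains exactly one of them. An active vertex is an end of its $(i,j)$-chain, or forms a chain by itself. So a chain contains at most two active vertices. When we switch a chain, we also interchange $i$ and $j$ in the lists of the active vertices on it. Every list then still consists of missed colors.

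If there are exactly three active vertices, then at least one of them is the only active vertex on its chain, and we can change its list without changing any other list. We do this three times, as shown in the table. In each round two of the three possible outcomes give a completion, and the third outcome is the starting point of the next round.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
lists of $v,y,w,s,t$ & colors & new list & colors of $vy,yw,ws,wt$\\
\hline
 & & $v:124$ & $1,2,3,4$\\
$234,\ 12,\ 234,\ 13,\ 24$ & $1,3$ & $y:23$ & $3,2,3,4$\\
 & & $w:124$ & continue\\
\hline
 & & $w:123$ & $2,1,3,2$\\
$234,\ 12,\ 124,\ 13,\ 24$ & $3,4$ & $s:14$ & $2,1,4,2$\\
 & & $t:23$ & continue\\
\hline
 & & $y:24$ & $2,4,1,2$\\
$234,\ 12,\ 124,\ 13,\ 23$ & $1,4$ & $s:34$ & $2,1,4,2$\\
 & & $v:123$ & continue\\
\hline
\end{tabular}
\end{center}

We are left with the lists $v:123$, $y:12$, $w:124$, $s:13$, $t:23$. Switch the $(3,4)$-chain of $w$, so that the list of $w$ becomes $123$. The lists of $v$ and $y$ still contain $1$ and $2$, the list of $s$ still contains $1$, and the list of $t$ still contains $2$. At most one of the lists of $s$ and $t$ has changed. If the list of $t$ is unchanged, then $1,2,1,3$ is a completion. If the list of $s$ is unchanged, then $2,1,3,2$ is a completion. \qed

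\section{Concluding remarks and open problems}\label{sec:concl}
\begin{itemize}
\item
Vizing's conjecture says that the total deficiency of a $\Delta$-critical graph is at most $n-3$, whereas we proved that it is $O(\Delta^{2/3}n)$. A natural intermediate goal is the bound $O(n)$. Our constants were not optimized, and Theorem \ref{t-main} improves on \cite{CC2} only when $\Delta$ is large.
\item
Theorem \ref{t-tail} gives no information for $k\le\Delta^{2/3}$. The loss comes mainly from Lemma \ref{l-random}, where prescribing one missing color costs a factor of order $k/\Delta$. Is it true that, for every $\epsilon>0$, at most $\epsilon n$ vertices have deficiency larger than some constant depending only on $\epsilon$?
\item
The conjecture would imply that there are $O(n/\Delta)$ vertices of degree at most $\Delta/2$. Theorem \ref{t-tail} gives $O(\Delta^{-1/3}n)$. Closing this gap may be easier than handling vertices of small deficiency, since each of these vertices misses at least half of the colors.
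\end{itemize}

\end{document}
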